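\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in,a4paper]{geometry}
\usepackage[colorlinks=true]{hyperref}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\ree}{\mathbb{R}^{n+1}}
\newcommand{\dd}{\mathbb{D}}
\newcommand{\pom}{\partial\Omega}
\newcommand{\Car}{\mathcal{C}}
\newcommand{\El}{\mathcal{E}}
\newcommand{\Lay}{\mathcal{L}}
\newcommand{\Var}{\mathcal{V}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\BMO}{\mathrm{BMO}}
\newcommand{\CM}{\mathrm{CM}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\osc}{osc}
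\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Elliptic measure beyond the square Carleson condition]{Necessary and sufficient conditions for the $A_\infty$ property of elliptic measure beyond the square Carleson condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{31B05, 35J08, 35J25, 42B37}
\keywords{Elliptic measure, Green function, 1-sided NTA domains, capacity density condition, $A_\infty$ weights, Carleson measures, BMO, perturbation}

\begin{abstract}
Let $\Omega\subset\ree$, $n\ge2$, be a bounded 1-sided NTA domain with the capacity density condition, and let $L_0=-\dv(A_0\nabla)$ and $L=-\dv(A\nabla)$ be real elliptic operators with measurable, possibly non-symmetric, coefficients. Their elliptic measures are known to be $A_\infty$ with respect to each other if the square of the disagreement of $A$ and $A_0$ satisfies a Carleson condition. That condition is not necessary. We give necessary and sufficient conditions whenever \emph{some} finite power of the disagreement satisfies a Carleson condition. For the fourth power, the $A_\infty$ property holds if and only if the first variation of elliptic measure, an explicit linear function of $A-A_0$, belongs to BMO. For the power $2m+2$ the criterion is a polynomial of degree $m$ in $A-A_0$, which also detects singularity of the measures, and the exponent $2m+2$ is optimal for every $m$. We obtain corresponding criteria for coefficients whose oscillation violates the Dahlberg--Kenig--Pipher condition. The case $m=0$ gives a new proof of the large constant perturbation theorem, without sawtooth domains or square function estimates.
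\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction and Main results}

This paper addresses the question of when two divergence form elliptic operators have elliptic measures which are mutually absolutely continuous in a quantitative way. Let $\Omega\subset\ree$, $n\ge2$, be a bounded domain. For $\Lambda\ge1$, denote by $\El_\Lambda$ the set of real measurable matrices $A$ on $\Omega$, symmetric or not, with
\begin{equation}\label{eq:ell}
A(X)\xi\cdot\xi\ge\Lambda^{-1}|\xi|^2,\qquad |A(X)\xi|\le\Lambda|\xi|,\qquad \xi\in\ree,\ \text{a.e. }X\in\Omega.
\end{equation}
We call $A$ elliptic if it lies in some $\El_\Lambda$. The operator $L=-\dv(A\nabla)$ has elliptic measures $\omega_A^X$ and a Green function $G_A(X,\cdot)$. It is convenient to average the pole $X$ over a fixed ball $D_0$ with $4D_0\subset\Omega$, and we write $\omega_A$ and $G_A$ for these averages. For a reference operator $L_0=-\dv(A_0\nabla)$ we write simply $\omega_0$ and $G_0$.

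The examples of Caffarelli, Fabes, and Kenig \cite{CFK} and of Modica and Mortola \cite{MM} show that $\omega_A$ and $\omega_0$ can be mutually singular, even in a smooth domain and for continuous coefficients. Positive results are usually stated in terms of the size of $H=A-A_0$. Set $\delta(X)=\dist(X,\pom)$ and $\varrho(H)(X)=\|H\|_{L^\infty(B(X,\delta(X)/2))}$. Given a bounded function $\varrho\ge0$, write $\varrho\in\CM_q$ if
\begin{equation}\label{eq:CM}
\sup_{x\in\pom,\ r>0}\ \frac1{\omega_0(B(x,r)\cap\pom)}\iint_{B(x,r)\cap\Omega}\varrho(X)^q\,\frac{G_0(X)}{\delta(X)^2}\,dX<\infty.
\end{equation}
These classes grow with $q$. For the Laplacian in a chord-arc domain, \eqref{eq:CM} says that $\varrho^q\delta^{-1}dX$ is a Carleson measure. After the works \cite{FJK,D,F}, Fefferman, Kenig, and Pipher \cite{FKP} identified the \emph{square} Carleson condition as the one which preserves the $A_\infty$ property. Their theorem was carried to rougher domains in \cite{MPT,CHM,CHMT}. Finally, Akman, Hofmann, Martell, and Toro \cite{AHMT1,AHMT2} proved that
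\begin{equation}\label{eq:FKP}
\varrho(A-A_0)\in\CM_2\quad\Longrightarrow\quad\omega_A\in A_\infty(\omega_0)
\end{equation}
in every 1-sided NTA domain with the capacity density condition (CDC); see also \cite{FP}.

The hypothesis in \eqref{eq:FKP} is optimal among conditions on the size of $A-A_0$ \cite{FKP}. For an individual operator, however, it is far from necessary, because it ignores cancellation. Beyond $\CM_2$ there are both good and bad perturbations, and one would like to tell them apart. The known characterizations of $A_\infty$, such as those in \cite{CHMT,CDMT,FP}, are stated in terms of the solutions of the perturbed operator itself.

Our goal is to give a criterion which involves only $A-A_0$ and the unperturbed operator, and which applies as soon as $\varrho(A-A_0)\in\CM_q$ for some $q<\infty$. We begin with $q=4$, where the answer is linear. For a Lipschitz function $f$ on $\pom$, let $u_f\in W^{1,2}(\Omega)$ solve $L_0u_f=0$ with boundary values $f$. The \emph{first variation} of $\omega_0$ in the direction of a bounded matrix $H$ is the functional
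\begin{equation}\label{eq:V}
\Var(H)(f):=-\iint_\Omega H\nabla u_f\cdot\nabla G_0\,dX .
\end{equation}
We say that $\Var(H)\in\BMO(\omega_0)$ if there is $b\in\BMO(\pom,\omega_0)$ such that $\Var(H)(f)=\int fb\,d\omega_0$ for all Lipschitz $f$.

\begin{theorem}\label{thm:four}
Let $\Omega\subset\ree$, $n\ge2$, be a bounded 1-sided NTA domain satisfying the CDC \textup{(}cf.\ Definitions \ref{def:nta} and \ref{def:cdc}\textup{)}. Let $A_0$ and $A$ be elliptic, and suppose that $\varrho(A-A_0)\in\CM_4$. Then
\[
\omega_A\in A_\infty(\omega_0)\quad\Longleftrightarrow\quad\Var(A-A_0)\in\BMO(\omega_0).
\]
\end{theorem}

Thus, within $\CM_4$, sums and multiples of good perturbations are good, as long as ellipticity is kept. For instance, if $A_0$ is the symmetric part of $A$ and $\varrho(A-A^\top)\in\CM_4$, then $\omega_A\in A_\infty(\omega_0)$ if and only if $\omega_{A^\top}\in A_\infty(\omega_0)$.

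For larger exponents we use the dyadic grid $\dd$ on $\pom$ (see Section \ref{ss:dyadic}). If $\widehat Q$ is the parent of $Q\in\dd$, let
\begin{equation}\label{eq:F}
F_Q(A):=\log\frac{\omega_A(Q)}{\omega_A(\widehat Q)},\qquad
T_Q^m(H):=\sum_{s=1}^m\frac1{s!}\,\frac{d^s}{d\tau^s}F_Q(A_0+\tau H)\Big|_{\tau=0},
\end{equation}
with $F_Q=0$ for the top cube. We will prove that these derivatives exist. Each $T^m_Q$ is a polynomial of degree at most $m$ in $H$, and it is computed by solving linear problems for $L_0$ and its transpose (see Remark \ref{rem:explicit}).

\begin{theorem}\label{thm:all}
Let $\Omega$ be as in Theorem \ref{thm:four}, let $A_0$ and $A=A_0+H$ be elliptic, and suppose that $\varrho(H)\in\CM_{2m+2}$ for some integer $m\ge0$. Write $T_Q=T_Q^m(H)$.
\begin{enumerate}
\item[(a)] One has $\omega_A\in A_\infty(\omega_0)$ if and only if
\begin{equation}\label{eq:crit}
\sup_{Q_0\in\dd}\ \frac1{\omega_0(Q_0)}\sum_{Q\subset Q_0}|T_Q|^2\,\omega_0(Q)<\infty.
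\end{equation}
\item[(b)] For $\omega_0$-a.e.\ $y\in\pom$, the density of the absolutely continuous part of $\omega_A$ with respect to $\omega_0$ is positive at $y$ if and only if $\sum_{Q\ni y}|T_Q|^2<\infty$. In particular, $\omega_A\perp\omega_0$ if and only if this series diverges $\omega_0$-a.e.
\item[(c)] If $\omega_{A_0+\tau H}\in A_\infty(\omega_0)$ for $m$ distinct non-zero values of $\tau$, then this holds for all $\tau$. Here $\tau$ ranges over the values for which $A_0+\tau H$ is elliptic.
\end{enumerate}
\end{theorem}

For $m=0$ we have $T_Q=0$ and we recover \eqref{eq:FKP}, which is not used in the proof. To see the range of the theorem, suppose that $|A-A_0|\lesssim(\log\frac1\delta)^{-\gamma}$ near $\pom$. Then \eqref{eq:FKP} applies when $\gamma>1/2$, Theorem \ref{thm:four} when $\gamma>1/4$, and Theorem \ref{thm:all} for every $\gamma>0$.

The second classical sufficient condition for $A_\infty$, due to Kenig and Pipher \cite{KP}, is also quadratic. It amounts to $\osc A\in\CM_2$, where $\osc A(X)$ is the essential oscillation of $A$ on $B(X,\delta(X)/2)$. Feneuil and Poggi \cite{FP} obtained a version for scalar multiples of an arbitrary $A_0$. In this setting $A$ need not have boundary values at all, and we again obtain exact criteria past the exponent $2$.

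\begin{theorem}\label{thm:osc}
Let $\Omega$ be as in Theorem \ref{thm:four}.
\begin{enumerate}
\item[(i)] Let $A_0$ be elliptic, and let $a$ be a scalar function, bounded above and below by positive constants, with $\osc a\in\CM_4$. Then
\[
\omega_{aA_0}\in A_\infty(\omega_0)\quad\Longleftrightarrow\quad\Var\big((\log a)A_0\big)\in\BMO(\omega_0).
\]
\item[(ii)] Suppose that $\Omega$ is a chord-arc domain and $A_0=\Id$. Let $A$ be elliptic with $\osc A\in\CM_{2m+2}$, and let $A_Q$ be the average of $A$ over a Whitney cube containing a corkscrew point of $Q$. Then parts \textup{(a)} and \textup{(b)} of Theorem \ref{thm:all} hold with
\[
T_Q=\sum_{s=0}^m\frac1{s!}\,\frac{d^s}{d\tau^s}F_Q\big(A_Q+\tau(A-A_Q)\big)\Big|_{\tau=0}-F_Q(\Id).
\]
\end{enumerate}
\end{theorem}

In (ii) only constant coefficient equations have to be solved. In the unit ball, with Poisson operators $P_r$, the condition in (i) for $-\dv(a\nabla)$ is that the distribution $\int_{1/2}^1(\partial_rP_r)[\log a(r\,\cdot)]\,dr$ belong to BMO on the sphere; see \eqref{eq:ball}. Our last result shows that the exponents in Theorems \ref{thm:four} and \ref{thm:all} cannot be increased.

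\begin{theorem}\label{thm:sharp}
Let $\Omega$ be the unit ball, $A_0=\Id$, and $m\ge0$. There is a diagonal elliptic matrix $A=\Id+H$ such that $\varrho(H)\in\CM_q$ for every $q>2m+2$ and $T^m_Q(H)$ satisfies \eqref{eq:crit}, but $\omega_A\notin A_\infty(\omega_0)$. If $m=1$, then $\Var(H)\in\BMO(\omega_0)$.
\end{theorem}

We stress that some finite Carleson exponent is always assumed. We do not characterize $A_\infty$ for completely arbitrary pairs of operators, and Theorem \ref{thm:sharp} shows that no fixed $T^m$ can do so.

The main tool requires no closeness assumption. We show that $F_Q$ is a smooth function of $A\in L^\infty$, with bounds independent of $Q$, and that its $s$-th derivative in the direction $H$ is controlled by an average of $|H|^s$ with exponential tails (Propositions \ref{prop:smooth} and \ref{prop:local}). A Taylor remainder of order $m+1$ is then square summable in the Carleson sense when $\varrho(H)\in\CM_{2m+2}$. One difficulty is that the averages involve the elliptic measures of intermediate operators, which may be singular with respect to $\omega_0$. We get around it by comparing them with auxiliary dyadic $A_\infty$ weights (Lemma \ref{lem:avg}).

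The paper is organized in the following way. Section \ref{sec:prelim} collects definitions and known facts. Section \ref{sec:dep} studies elliptic measure as a function of the coefficients. The four theorems are proved in Section \ref{sec:proofs}.

Several ideas come from earlier work. Differentiating elliptic measure along a segment of operators goes back to Dahlberg \cite{D}. The description of $A_\infty$ by a square Carleson condition on the weight is due to Fefferman, Kenig, and Pipher \cite{FKP} and to Buckley \cite{B}. In the plane, analytic dependence on the coefficients underlies the BMO Teichm\"uller theory of Astala and Zinsmeister \cite{AZ}. For one-dimensional Schr\"odinger operators, the principle that a weaker decay hypothesis suffices once the linear term is controlled appears in Killip's work \cite{K}. Homogenization at Whitney scales, on which Theorem \ref{thm:sharp} relies, was used by David, Gloria, Mayboroda, and Qi \cite{DGMQ} to construct operators with $A_\infty$ elliptic measure.

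\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and conventions}

\begin{itemize}
\item Constants $c,C$, and those implicit in $\lesssim$ and $\approx$, may depend on $n$, on the constants of $\Omega$ and $D_0$, on ellipticity, and on the order of a derivative. In Section \ref{sec:proofs} they may also depend on the fixed data of the statement being proved. They never depend on the cubes involved.
\item Surface balls are denoted by $\Delta(x,r)=B(x,r)\cap\pom$, $x\in\pom$.
\item For a matrix function $H$ we write $\|H\|=\|H\|_{L^\infty(\Omega)}$, using the operator norm pointwise. The sets $\El_\Lambda$ are convex, and their union is open in $L^\infty$.
\item $D^sF(A)[H_1,\dots,H_s]$ is the $s$-th Fr\'echet derivative of $F$ on $L^\infty$, and $[H^s]$ stands for $[H,\dots,H]$.
\end{itemize}

\subsection{Some definitions}

\begin{definition}[\bf 1-sided NTA and chord-arc domains]\label{def:nta}
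A domain $\Omega$ is \emph{1-sided NTA}, or uniform, if the following two conditions hold. First, each $B(x,r)\cap\Omega$ with $x\in\pom$ and $0<r<\diam\pom$ contains a ball of radius $cr$, whose center is called a corkscrew point. Second, any $X,X'\in\Omega$ are joined by a chain of at most
\[
C\Big(2+\log^+\frac{|X-X'|}{\min\{\delta(X),\delta(X')\}}\Big)
\]
consecutively overlapping balls $B\subset\Omega$ with $\dist(B,\pom)\approx\diam B$. If in addition $\ree\setminus\overline\Omega$ has corkscrew points and $\mathcal H^n(\Delta(x,r))\approx r^n$ for $0<r<\diam\pom$, then $\Omega$ is a \emph{chord-arc domain}.
\end{definition}

\begin{definition}[\bf Capacity density condition]\label{def:cdc}
The domain $\Omega$ satisfies the \emph{CDC} if
\[
\operatorname{Cap}_2\big(\overline{B(x,r)}\setminus\Omega,\,B(x,2r)\big)\ge c\,r^{n-1},\qquad x\in\pom,\ 0<r<\diam\pom.
\]
\end{definition}

\begin{definition}[\bf The class $A_\infty$]
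For doubling measures $\mu,\nu$ on $\pom$, we write $\mu\in A_\infty(\nu)$ if $\mu\ll\nu$ and $d\mu/d\nu$ satisfies a reverse H\"older inequality with respect to $\nu$, with some exponent $p>1$, uniformly on surface balls.
\end{definition}

For elliptic measures in a bounded domain this agrees with the definition in \cite{AHMT1}, by Harnack's inequality and the change of pole formula. From now on $\Omega$ is as in Theorem \ref{thm:four}.

\subsection{Dyadic cubes and Carleson sequences}\label{ss:dyadic}

We use the dyadic grid of \cite[Section 2.3]{AHMT1}. After a dilation, $\diam\pom\approx1$ and $\dd=\bigcup_{k\ge0}\dd_k$, where the $\dd_k$ are nested finite Borel partitions of $\pom$ and $\dd_0=\{\pom\}$. A cube $Q\in\dd_k$ has length $\ell(Q)=2^{-k}$ and a center $x_Q$ with
\[
\Delta(x_Q,c\ell(Q))\subset Q\subset\Delta(x_Q,C\ell(Q)).
\]
Cubes of different generations are regarded as different, and inclusions between cubes refer to the tree order. We write $Q^{(l)}$ for the $l$-th ancestor of $Q$. Two cubes are \emph{neighbors}, $P\sim Q$, if one is the parent of the other, or if $\ell(P)=\ell(Q)\ge\dist(P,Q)$. Each cube has boundedly many neighbors.

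Decompose $\Omega$ into dyadic Whitney cubes $I$ with $4\diam I\le\dist(4I,\pom)\le\dist(I,\pom)\le40\diam I$. Assign each $I$ to one cube $R\in\dd$ with $\ell(R)=\ell(I)$ which contains a point of $\pom$ nearest to $I$. Let $W_R$ be the union of the boundedly many cubes $I$ assigned to $R$, and let $W_R^*$ be the union of the corresponding $2I$. Set
\[
|H|_R:=\|H\|_{L^\infty(W_R)},
\]
which is $0$ if $W_R$ is empty.

A \emph{dyadic weight} is a function $\mu:\dd\to(0,\infty)$ which is additive over children and satisfies $\mu(\widehat Q)\lesssim\mu(Q)$. It defines a measure on the compact space of infinite branches of $\dd$, and there the usual theory of dyadic $A_\infty$ weights applies \cite{CF,GR}. Every doubling measure on $\pom$ gives a dyadic weight, and nothing is lost in this identification because cubes separate points. For two doubling measures, dyadic $A_\infty$ is equivalent to $A_\infty$: a surface ball is covered by boundedly many cubes of comparable measure, and conversely.

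For a dyadic weight $\nu$, let $\Car(\nu)$ be the Banach space of sequences $\gamma=(\gamma_Q)_{Q\in\dd}$ with
\[
\|\gamma\|_{\Car(\nu)}^2:=\sup_{Q_0\in\dd}\frac1{\nu(Q_0)}\sum_{Q\subset Q_0}|\gamma_Q|^2\,\nu(Q)<\infty.
\]
A \emph{Carleson family} is a subset of $\dd$ whose indicator is in $\Car(\nu)$. Clearly $|\gamma_Q|\le\|\gamma\|_{\Car(\nu)}$. If $\nu$ is a doubling measure on $\pom$, then
\begin{equation}\label{eq:ops}
\big\|(\gamma_{Q^{(l)}})_Q\big\|_{\Car(\nu)}\le(l+1)^{1/2}\|\gamma\|_{\Car(\nu)},
\qquad
\Big\|\Big(\sum_{P\sim Q}|\gamma_P|\Big)_Q\Big\|_{\Car(\nu)}\lesssim\|\gamma\|_{\Car(\nu)},
\end{equation}
where $\gamma_{Q^{(l)}}=0$ if there is no such ancestor. For the first inequality, treat the top $l$ generations in $Q_0$ separately. The second follows from doubling. In particular, the cubes within a bounded number of steps of a Carleson family form a Carleson family.

The next lemma is essentially known; for (a) see \cite{FKP,B}. We include the short proof.

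\begin{lemma}\label{lem:dyadic}
Let $\mu,\nu$ be dyadic weights and $d_Q=\log\frac{\mu(Q)}{\mu(\widehat Q)}-\log\frac{\nu(Q)}{\nu(\widehat Q)}$.
\begin{enumerate}
\item[(a)] $d\in\Car(\nu)$ if and only if $\mu$ is in dyadic $A_\infty(\nu)$.
\item[(b)] In that case $\Car(\mu)=\Car(\nu)$, with equivalent norms.
\item[(c)] For $\nu$-a.e.\ $y$, the density of the absolutely continuous part of $\mu$ is positive at $y$ if and only if $\sum_{Q\ni y}d_Q^2<\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
The sequence $d$ is bounded, and $\sum_{\widehat Q=P}(e^{d_Q}-1)\nu(Q)=0$ for every $P$. Hence
\begin{equation}\label{eq:ent}
-\sum_{\widehat Q=P}d_Q\,\nu(Q)=\sum_{\widehat Q=P}(e^{d_Q}-1-d_Q)\,\nu(Q)\approx\sum_{\widehat Q=P}d_Q^2\,\nu(Q).
\end{equation}
Summing over $P\subset Q_0$, we see that $d\in\Car(\nu)$ if and only if the relative entropy of $\nu|_{Q_0}/\nu(Q_0)$ with respect to $\mu|_{Q_0}/\mu(Q_0)$ is bounded uniformly in $Q_0$. This holds for $A_\infty$ weights, by the reverse Jensen inequality. Conversely, by Jensen's inequality such a bound gives $\mu(E)\ge c\,\mu(Q_0)$ whenever $E\subset Q_0$ and $\nu(E)\ge\nu(Q_0)/2$, which is the $A_\infty$ condition.

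For (b), let $\gamma\in\Car(\nu)$. By the John--Nirenberg inequality, the function $\sum_{Q\subset Q_0}\gamma_Q^2\one_Q$ has norm at most $C_p\|\gamma\|_{\Car(\nu)}^2$ in $L^p(Q_0,\nu/\nu(Q_0))$ for every $p<\infty$. The H\"older and reverse H\"older inequalities then bound its $\mu$-average on $Q_0$. The roles of $\mu$ and $\nu$ are symmetric.

For (c), let $Q_k\in\dd_k$ contain $y$. The density at $y$ is the a.e.\ limit of $\mu(Q_k)/\nu(Q_k)$. The logarithm of this ratio has a Doob decomposition $M_k-V_k$, where $M$ is a $\nu$-martingale. By \eqref{eq:ent}, the increments of $V$ are comparable to the conditional expectations of $d_{Q_k}^2$, and $\langle M\rangle\lesssim V$. So, up to null sets, $M_k$ converges where $V_\infty<\infty$, and $M_k/V_k\to0$ where $V_\infty=\infty$. The density is therefore positive exactly where $V_\infty<\infty$. Since $d$ is bounded, the conditional Borel--Cantelli lemma identifies this set with $\{\sum_kd_{Q_k}^2<\infty\}$.
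\end{proof}

\subsection{Elliptic measure and the Green function}

The function $G_A\in W_0^{1,2}(\Omega)$ is characterized by
\begin{equation}\label{eq:G}
\iint_\Omega A\nabla\varphi\cdot\nabla G_A\,dX=\frac1{|D_0|}\iint_{D_0}\varphi\,dX,\qquad\varphi\in W^{1,2}_0(\Omega).
\end{equation}
We need the following standard facts. For (a)--(d) see \cite[Sections 2.3 and 2.5]{AHMT1} and the references there. The boundary Harnack principle for non-symmetric operators in uniform domains is proved in \cite{LS}, and the H\"older estimate in (e) follows from it by the usual iteration \cite{JK}.

\begin{lemma}\label{lem:pde}
There are $\beta\in(0,1)$ and $M>1$ such that the following hold uniformly for $A\in\El_\Lambda$.
\begin{enumerate}
\item[(a)] $\omega_A$ is a doubling probability measure. For $Q\in\dd$ and $t>0$ one has $\omega_A(\partial Q)=0$ and
\[
\omega_A\big(\{y\in Q:\dist(y,\pom\setminus Q)\le t\,\ell(Q)\}\big)\lesssim t^\beta\omega_A(Q).
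\]
\item[(b)] $\omega_A^X(\pom\setminus\Delta(x,r))\lesssim(|X-x|/r)^\beta$.
\item[(c)] $G_A\approx\ell(R)^{1-n}\omega_A(R)$ on $W_R^*$, and $\|\nabla G_A\|_{L^2(W_R)}\lesssim\ell(R)^{(1-n)/2}\omega_A(R)$.
\item[(d)] For $\varphi\in C_c^\infty(\ree)$,
\[
\int_{\pom}\varphi\,d\omega_A=\frac1{|D_0|}\iint_{D_0}\varphi\,dX-\iint_\Omega A\nabla\varphi\cdot\nabla G_A\,dX,
\]
and the analogous formula holds for a point pole outside the support of $\varphi$.
\item[(e)] Let $x\in\pom$ and $r\le c$. Let $f,g>0$ solve $\dv(A^\top\nabla\,\cdot)=0$ in $B(x,Mr)\cap\Omega$ and vanish continuously on $\Delta(x,Mr)$. Then there is $c_*>0$ such that
\[
\frac{f(Z)}{g(Z)}\approx c_*,\qquad\Big|\frac{f(Z)}{g(Z)}-c_*\Big|\lesssim c_*\Big(\frac{|Z-x|}r\Big)^\beta,\qquad Z\in B(x,r)\cap\Omega.
\]
\end{enumerate}
\end{lemma}

\begin{remark}\label{rem:comp}
Suppose that two Green functions solve the same homogeneous equation in $B(x,r)\cap\Omega$ and satisfy $G\le\lambda G'$ there. Then the corresponding measures satisfy $\omega\le\lambda\omega'$ on $\Delta(x,r)$. This follows from (d), because $\lambda G'-G$, extended by zero, is a subsolution in $B(x,r)$.
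\end{remark}

\begin{remark}\label{rem:cont}
If $A_k\to A$ a.e., with $A_k\in\El_\Lambda$, then $G_{A_k}\to G_A$ in $W_0^{1,2}(\Omega)$ by \eqref{eq:G} and dominated convergence. By (d), $\omega_{A_k}\to\omega_A$ weakly. By (a), $F_Q(A_k)\to F_Q(A)$ for every $Q$.
\end{remark}

We write $\Car=\Car(\omega_0)$. Part (c) shows that
\begin{equation}\label{eq:disc}
\varrho\in\CM_q\quad\Longleftrightarrow\quad\Big(\Big(\ell(R)^{-n-1}\iint_{W_R}\varrho^q\,dX\Big)^{1/2}\Big)_{R\in\dd}\in\Car.
\end{equation}

Finally, let $A$ and $A+H$ be elliptic, with $H$ compactly supported in $\Omega$. For a Borel set $E\subset\pom$ let $u_E(X)=\omega_A^X(E)$. Then
\begin{equation}\label{eq:pert}
\omega_{A+H}(E)-\omega_A(E)=-\iint_\Omega H\nabla u_E\cdot\nabla G_{A+H}\,dX.
\end{equation}
Indeed, for Lipschitz data in place of $\one_E$, this is \eqref{eq:G} for $A+H$, with $\varphi$ the difference of the two solutions. It extends to bounded Borel data by bounded convergence and Caccioppoli's inequality.

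\section{Elliptic measure as a function of the coefficients}\label{sec:dep}

\subsection{The first variation}

We first describe the position of a cube $R$ relative to a cube $Q$. Let $i\ge0$ be the least integer with
\[
\ell(R)\le\ell(Q^{(i)})\quad\text{and}\quad\dist(R,Q^{(i)})\le\ell(Q^{(i)}),
\]
and define $j\ge0$ by $\ell(R)=2^{-j}\ell(Q^{(i)})$. We then say that $R$ lies in the layer $\Lay_{i,j}(Q)$, and we set
\[
N=N(Q,R):=i+j,\qquad w_A(Q,R):=\frac{\omega_A(R)}{\omega_A(Q^{(i)})}.
\]
Note that $R^{(j)}\sim Q^{(i)}$. By doubling,
\begin{equation}\label{eq:w}
\sum_{R\in\Lay_{i,j}(Q)}w_A(Q,R)\lesssim1,\qquad
w_A(Q,R)\approx\exp\Big(\sum_{l=0}^{j-1}F_{R^{(l)}}(A)\Big)\gtrsim2^{-CN}.
\end{equation}

Let $i_0$ be a large constant, fixed in the next proof. Call $R\in\Lay_{i,j}(Q)$ an \emph{edge cube} for $Q$ if $i<i_0$ and $\Delta(x_R,2^{j/2}\ell(R))$ meets at least two cubes of the generation of $Q$. Put $\kappa(Q,R)=1$ for edge cubes, and $\kappa(Q,R)=2^{-\beta N/4}$ otherwise. We often omit the arguments $(Q,R)$.

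\begin{lemma}\label{lem:kernel}
There is $\eta\in(0,1)$ such that, for all $A\in\El_\Lambda$ and $Q\in\dd$,
\begin{equation}\label{eq:layer}
\sum_{R\in\Lay_{i,j}(Q)}\kappa\,w_A\lesssim2^{-\eta(i+j)}.
\end{equation}
Moreover, let $Q'$ be the parent of $Q$ or a neighbor of the same generation, and let
\[
v=\frac{u_Q}{\omega_A(Q)}-\frac{u_{Q'}}{\omega_A(Q')}.
\]
Then for every $R\in\dd$ and $E\in\{Q,Q'\}$,
\begin{equation}\label{eq:kernel}
\iint_{W_R}|\nabla v|\,|\nabla G_A|\,dX\lesssim\kappa^2w_A,\qquad
\frac1{\omega_A(E)}\iint_{W_R}|\nabla u_E|\,|\nabla G_A|\,dX\lesssim w_A.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:w}, only edge cubes with $j$ large matter in \eqref{eq:layer}. Each of them lies in one of boundedly many cubes $P$ of the generation of $Q$, within distance $C2^{-j/2}\ell(P)$ of $\pom\setminus P$. So \eqref{eq:layer} follows from Lemma \ref{lem:pde}(a).

By Caccioppoli's inequality and Lemma \ref{lem:pde}(c), every solution $h$ of $\dv(A\nabla h)=0$ satisfies
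\begin{equation}\label{eq:cacc}
\iint_{W_R}|\nabla h|\,|\nabla G_A|\,dX\lesssim\omega_A(R)\,\inf_{t\in\mathbb R}\ \sup_{W_R^*}|h-t|.
\end{equation}

\noindent\textbf{Case 1:} $i<i_0$. The functions $v$ and $u_E/\omega_A(E)$ are bounded by $C/\omega_A(Q^{(i)})$. This gives the second estimate in \eqref{eq:kernel}, and also the first one for edge cubes. If $R$ is not an edge cube, the boundary values of $v$ equal a constant $t$ on $\Delta(x_R,2^{j/2}\ell(R))$. Then $|v-t|\lesssim2^{-\beta j/2}/\omega_A(Q^{(i)})$ on $W_R^*$ by Lemma \ref{lem:pde}(b), and \eqref{eq:cacc} applies.

\smallskip
\noindent\textbf{Case 2:} $i\ge i_0$. Let $X\in W_R^*$. By the minimality of $i$, either $j=0$ or $\dist(R,Q)>2^{i-1}\ell(Q)$. Since $\delta(X)\approx\ell(R)$ and $\dist(X,R)\lesssim\ell(R)$, in both cases $|X-x_Q|\gtrsim2^i\ell(Q)$. Take $r=c\,2^i\ell(Q)$, with $c\le1/4$ so small that $B(x_Q,Mr)$ misses $X$ and $D_0$. We fix $i_0$ so that $Q\cup Q'\subset\Delta(x_Q,C\ell(Q))\subset\Delta(x_Q,r)$.

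Apply Lemma \ref{lem:pde}(e) to $G_A(X,\cdot)$ and $G_A$, and then Remark \ref{rem:comp}. We obtain
\[
\Big|\frac{u_E(X)}{\omega_A(E)}-c_*\Big|\lesssim2^{-\beta i}c_*,\qquad
c_*\approx\frac{\omega_A^X(\Delta(x_Q,r))}{\omega_A(\Delta(x_Q,r))}\lesssim\frac{2^{-\beta j}}{\omega_A(Q^{(i)})}.
\]
For $j\ge1$ the last step uses Lemma \ref{lem:pde}(b), since $\Delta(x_Q,r)$ misses $\Delta(x_R,2^{j-2}\ell(R))$. Thus $|v(X)|\lesssim2^{-\beta N}/\omega_A(Q^{(i)})$ and $u_E(X)/\omega_A(E)\lesssim1/\omega_A(Q^{(i)})$. Now use \eqref{eq:cacc}.
\end{proof}

Write $v_Q$ for the function $v$ with $Q'=\widehat Q$. For compactly supported $H$, formula \eqref{eq:pert} gives
\begin{equation}\label{eq:DF}
\frac d{d\tau}F_Q(A+\tau H)\Big|_{\tau=0}=-\iint_\Omega H\nabla v_Q\cdot\nabla G_A\,dX.
\end{equation}
Integrate this along a segment and use Lemma \ref{lem:kernel}. Remark \ref{rem:cont} removes the assumption on the support, and we get, for all $A,A'\in\El_\Lambda$,
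\begin{equation}\label{eq:lip}
|F_Q(A)-F_Q(A')|\lesssim\sum_{k\ge0}2^{-\eta k/2}\max_{R:\,N(Q,R)=k}|A-A'|_R\lesssim\|A-A'\|.
\end{equation}
Together with \eqref{eq:w}, this yields
\begin{equation}\label{eq:ww}
w_{A'}(Q,R)\lesssim2^{C\|A-A'\|N}\,w_A(Q,R).
\end{equation}

\subsection{Smoothness, uniformly in the scale}

Fix $Q$, and let $S_k$ be the union of the sets $W_R$ with $N(Q,R)\le k$. These compact sets exhaust $\Omega$. Energy estimates alone lose a factor $2^{Ck}$ on $S_k$. The next lemma uses the real estimates above to reduce this to a polynomial loss.

\begin{lemma}\label{lem:hol}
Let $A\in\El_\Lambda$, and let $H$ be real, supported in $S_k$, with $\|H\|\le1$. Then $\tau\mapsto F_Q(A+\tau H)$ extends holomorphically to the disc $|z|<c(k+1)^{-4}$, and the extension is bounded by $C$.
\end{lemma}

\begin{proof}
For complex $|z|\le1/(2\Lambda)$, the Lax--Milgram lemma gives a solution $G_z$ of \eqref{eq:G} for the matrix $A+zH$. It is holomorphic in $z$, and $\|\nabla(G_z-G_A)\|_{L^2(\Omega)}\lesssim\|\nabla G_A\|_{L^2(S_k)}$. For $E\in\{Q,\widehat Q\}$ define
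\[
g(z)=1-\frac z{\omega_A(E)}\iint_\Omega H\nabla u_E\cdot\nabla G_z\,dX.
\]
Caccioppoli's inequality, doubling, and Lemma \ref{lem:pde}(c) give
\[
\|\nabla u_E\|_{L^2(S_k)}\lesssim2^{Ck}\ell(Q)^{\frac{n-1}2},\qquad
\|\nabla G_A\|_{L^2(S_k)}\lesssim2^{Ck}\ell(Q)^{\frac{1-n}2}\omega_A(Q).
\]
Hence $\log|g(z)|\le C(k+1)$.

For real $\tau$, \eqref{eq:pert} shows that $g(\tau)=\omega_{A+\tau H}(E)/\omega_A(E)$. By \eqref{eq:pert} at the base point $A+\tau H\in\El_{2\Lambda}$, the second estimate in \eqref{eq:kernel}, and \eqref{eq:w}, the derivative of $\log g(\tau)$ is $O((k+1)^2)$. So $|\log g(\tau)|\lesssim(k+1)^2|\tau|$.

The harmonic function $\operatorname{Re}\sqrt{-\mathrm{i}z}$ is comparable to $|z|^{1/2}$ in the closed upper half-plane. The maximum principle for $\log|g|$ in the upper half-disc, and likewise in the lower one, therefore gives
\[
\log|g(z)|\le C(k+1)^2|z|^{1/2},\qquad|z|\le1/(2\Lambda).
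\]
Thus $|g|\le2$ for $|z|\le c(k+1)^{-4}$. Since $g(0)=1$, Schwarz's lemma gives $|g-1|\le1/2$ on a disc six times smaller. There $\log g$ is holomorphic and bounded, for both choices of $E$. As $|F_Q(A)|\lesssim1$, the lemma follows.
\end{proof}

\begin{proposition}\label{prop:smooth}
Each $F_Q$ is a $C^\infty$ function on the set of elliptic matrices, and for every $s\ge0$,
\[
\sup_{Q\in\dd}\ \sup_{A\in\El_\Lambda}\|D^sF_Q(A)\|<\infty.
\]
\end{proposition}

\begin{proof}
Let $F^k(A)=F_Q(A\one_{S_k}+\Id\,\one_{\Omega\setminus S_k})$. By Remark \ref{rem:cont}, $F^k\to F_Q$ pointwise. The map $A\mapsto G_A\in W^{1,2}_0(\Omega)$ is real analytic, so $F^k$ is real analytic by \eqref{eq:pert} at the base point $\Id$.

Let $A\in\El_\Lambda$ and $\|H\|\le1$, and consider $h(\tau)=(F^{k+1}-F^k)(A+\tau H)$. By Lemma \ref{lem:hol}, $h$ is holomorphic and bounded by $C$ in a disc of radius $r\approx(k+1)^{-4}$. On the real diameter $|h|\lesssim2^{-ck}$, by \eqref{eq:lip} for the class $\El_{2\Lambda}$. The two constants theorem in the two half-discs gives $|h|\lesssim2^{-c'k}$ for $|z|\le r/2$. By Cauchy's inequalities and polarization,
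\[
\|D^s(F^{k+1}-F^k)(A)\|\lesssim(k+1)^{4s}2^{-c'k}.
\]
This is summable in $k$, and the derivatives of $F^0$ are bounded by Lemma \ref{lem:hol}.
\end{proof}

By \eqref{eq:lip} and Lemma \ref{lem:kernel}, formula \eqref{eq:DF} now extends to all bounded $H$, with an absolutely convergent integral.

\subsection{Localization of the higher derivatives}

We use the Landau--Kolmogorov inequality in the following form. If the derivatives of $h$ of all orders are bounded on a fixed interval, then for all $s$ and $\theta\in(0,1)$,
\begin{equation}\label{eq:LK}
\|h^{(s)}\|_\infty\lesssim\|h\|_\infty^{1-\theta},
\end{equation}
with a constant depending on $s$, $\theta$, the interval, and finitely many of these bounds.

\begin{proposition}\label{prop:local}
Let $\Lambda\ge2$, $A\in\El_{\Lambda/2}$, $s\ge1$, and $0<\theta<\eta$. With constants that may depend on $\theta$,
\begin{align}
|D^sF_Q(A)[H_1,\dots,H_s]|&\lesssim\|H_2\|\cdots\|H_s\|\sum_{R\in\dd}2^{\theta N}\kappa\,w_A\,|H_1|_R,\label{eq:multi}\\
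|D^sF_Q(A)[H^s]|&\lesssim\sum_{R\in\dd}2^{\theta N}\kappa\,w_A\,|H|_R^s.\label{eq:diag}
\end{align}
\end{proposition}

\begin{proof}
By polarization, for \eqref{eq:multi} it suffices to take $H_2=\dots=H_s=H$, with $\|H\|\le1$ and $\|H_1\|\le1$. Fix a small $\theta'\le1/\Lambda$ and consider
\[
h(\tau)=DF_Q(A+\tau H)[H_1],\qquad|\tau|\le\theta'.
\]
We must estimate $h^{(s-1)}(0)$, and all derivatives of $h$ are bounded by Proposition \ref{prop:smooth}.

If $H_1$ is supported in a single $W_R$, then \eqref{eq:DF}, \eqref{eq:kernel}, and \eqref{eq:ww} give $|h|\lesssim2^{C\theta'N}\kappa^2w_A$. Since $w_A\gtrsim2^{-CN}$, inequality \eqref{eq:LK} yields
\[
|h^{(s-1)}(0)|\lesssim\big(2^{C\theta'N}\kappa^2w_A\big)^{1-\theta'}\lesssim2^{\theta N}\kappa\,w_A,
\]
provided $\theta'$ is small enough. If instead $H_1$ vanishes on $S_k$, then $|h|\lesssim2^{-\eta k/2}$ by \eqref{eq:lip}, so that $|h^{(s-1)}(0)|\lesssim2^{-\eta k/4}$. Split a general $H_1$ into these pieces and let $k\to\infty$. This proves \eqref{eq:multi}.

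By \eqref{eq:multi} and \eqref{eq:layer}, it suffices to prove \eqref{eq:diag} when $H$ is supported in finitely many sets $W_{R_1},\dots,W_{R_K}$. Order them so that $|H|_{R_1}\le\dots\le|H|_{R_K}$, and let $H_{(k)}$ be the restriction of $H$ to the first $k$ of them. Then
\[
D^sF_Q(A)[H_{(k)}^s]-D^sF_Q(A)[H_{(k-1)}^s]=\sum_{l=0}^{s-1}D^sF_Q(A)\big[H\one_{W_{R_k}},H_{(k)}^l,H_{(k-1)}^{s-1-l}\big].
\]
Every entry on the right has norm at most $|H|_{R_k}$. So \eqref{eq:multi} bounds this difference by a constant times the term $R=R_k$ in \eqref{eq:diag}. It remains to sum over $k$.
\end{proof}

\begin{remark}\label{rem:explicit}
Let $g_0=G_0$, and let $g_s\in W_0^{1,2}(\Omega)$ solve $L_0^\top g_s=\dv(H^\top\nabla g_{s-1})$. For compactly supported $H$ and small $\tau$, formula \eqref{eq:pert} becomes
\[
\omega_{A_0+\tau H}(E)=\omega_0(E)-\sum_{s\ge1}\tau^s\iint_\Omega H\nabla u_E\cdot\nabla g_{s-1}\,dX,
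\]
where $u_E$ is the $L_0$-solution. Expanding the logarithm gives $T^m_Q(H)$. For general $H$, \eqref{eq:multi} shows that $T_Q^m(H)=\lim_kT_Q^m(H\one_{S_k})$.
\end{remark}

\section{Proof of the main results}\label{sec:proofs}

We fix $\Lambda$ so large that all matrices under consideration lie in $\El_{\Lambda/2}$. The quantities $\kappa$ and $\eta$ are those of $\El_\Lambda$, and Carleson families are taken with respect to $\omega_0$.

\subsection{A Taylor formula with Carleson remainder}

If $R\in\Lay_{i,j}(Q)$, then $Q,\dots,Q^{(i)},R^{(j)},\dots,R$ is a chain of $N+2$ consecutive neighbors. For a sequence $\gamma$, denote its sum along this chain by
\[
\gamma(Q,R):=\sum_{l=0}^i|\gamma_{Q^{(l)}}|+\sum_{l=0}^j|\gamma_{R^{(l)}}|.
\]
Set $\varepsilon=(\eta\log2)/4$.

\begin{lemma}\label{lem:avg}
Let $A'\in\El_\Lambda$, and suppose that $\mathcal B=\{J\in\dd:|F_J(A')-F_J(A_0)|>\varepsilon\}$ is a Carleson family. If $\gamma\in\Car$, then
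\[
\sigma_Q:=\sum_{R\in\dd}2^{\eta N/4}\,\kappa\,w_{A'}\,\gamma(Q,R)
\]
defines a sequence in $\Car$.
\end{lemma}

\begin{proof}
Define a dyadic weight $\mu$ as follows. Let $\mu(\pom)=1$. If some child of $P$ is in $\mathcal B$, divide $\mu(P)$ among the children in the proportions given by $\omega_{A'}$. Otherwise use the proportions given by $\omega_0$.

For the pair $(\mu,\omega_0)$, the sequence $d$ of Lemma \ref{lem:dyadic} is bounded and supported on a Carleson family. Hence $\Car(\mu)=\Car$, with equivalent norms. On the other hand, by construction,
\begin{equation}\label{eq:mu}
\frac{\omega_{A'}(J)}{\omega_{A'}(J^{(l)})}\le e^{\varepsilon l}\frac{\mu(J)}{\mu(J^{(l)})}.
\end{equation}
For $l\ge0$ let
\[
M_l(P)^2=\frac1{\mu(P)}\sum_{J:\,J^{(l)}=P}|\gamma_J|^2\mu(J).
\]
Then $\|M_l\|_{\Car(\mu)}\le\|\gamma\|_{\Car(\mu)}$. Therefore $\|M_l\|_\Car\lesssim\|\gamma\|_\Car$, uniformly in $l$.

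Let $\sigma_Q^{i,j}$ be the part of $\sigma_Q$ coming from $\Lay_{i,j}(Q)$. By the Cauchy--Schwarz inequality and \eqref{eq:layer}, followed by \eqref{eq:w} and \eqref{eq:mu},
\begin{align*}
(\sigma_Q^{i,j})^2&\lesssim2^{-\eta N/2}\sum_{R\in\Lay_{i,j}(Q)}w_{A'}\,\gamma(Q,R)^2\\
&\lesssim2^{-\eta N/2}(N+2)\Big(\sum_{l=0}^i|\gamma_{Q^{(l)}}|^2+e^{\varepsilon N}\sum_{l=0}^j\ \sum_{P\sim Q^{(i)}}M_l(P)^2\Big).
\end{align*}
Since $e^{\varepsilon N}=2^{\eta N/4}$, the estimates \eqref{eq:ops} give $\|\sigma^{i,j}\|_\Car^2\lesssim2^{-\eta N/4}(N+2)^3\|\gamma\|_\Car^2$. The norms are thus summable over $i$ and $j$.
\end{proof}

The next statement covers both perturbations and oscillating coefficients. It allows the base point of the expansion to depend on the cube.

\begin{proposition}\label{prop:taylor}
Let $K$ be a compact convex subset of a Euclidean space, and let $p\mapsto A^p\in\El_{\Lambda/2}$ be an affine map on $K$ such that $\omega_{A^p}\in A_\infty(\omega_0)$ for every $p\in K$. Let $A\in\El_{\Lambda/2}$ and $p_R\in K$ for $R\in\dd$, and set
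\[
\alpha_R=|A-A^{p_R}|_R+\max_{P\sim R}|p_R-p_P|.
\]
Suppose that $\alpha^{m+1}\in\Car$, and define
\[
T_Q=\sum_{s=0}^m\frac1{s!}D^sF_Q(A^{p_Q})\big[(A-A^{p_Q})^s\big]-F_Q(A_0).
\]
Then the sequence $e_Q=F_Q(A)-F_Q(A_0)-T_Q$ belongs to $\Car$. Consequently, parts \textup{(a)} and \textup{(b)} of Theorem \ref{thm:all} hold with this $T$.
\end{proposition}

\begin{proof}
Summing along the chain from $Q$ to $R$, we have
\begin{equation}\label{eq:chain}
|A-A^{p_Q}|_R\lesssim\alpha(Q,R).
\end{equation}
For $\tau\in[0,1]$ and $p\in K$ write $A_{\tau,p}=(1-\tau)A^p+\tau A$.

\smallskip
\noindent\textbf{Step 1:} \emph{Each $A_{\tau,p}$ satisfies the hypothesis of Lemma \ref{lem:avg}.} Given $J\in\dd$, let $p'=(1-\tau)p+\tau p_J$. Then $A_{\tau,p}-A^{p'}=\tau(A-A^{p_J})$. By \eqref{eq:lip} and \eqref{eq:chain}, for every $k_0$,
\[
|F_J(A_{\tau,p})-F_J(A^{p'})|\lesssim2^{-\eta k_0/2}+\max_{R:\,N(J,R)\le k_0}\alpha(J,R).
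\]
Fix $k_0$ large. The left side can then exceed $\varepsilon/3$ only if $J$ is within $k_0+1$ steps of a cube $P$ with $\alpha_P\ge c$. These cubes $J$ form a Carleson family, because $\alpha^{m+1}\in\Car$.

By \eqref{eq:lip} there is a finite set $K_0\subset K$ such that each $p'\in K$ has a point $p''\in K_0$ with $\sup_J|F_J(A^{p'})-F_J(A^{p''})|\le\varepsilon/3$. By Lemma \ref{lem:dyadic}(a), the cubes $J$ with $|F_J(A^{p''})-F_J(A_0)|>\varepsilon/3$ for some $p''\in K_0$ form a Carleson family. The triangle inequality completes Step 1.

\smallskip
\noindent\textbf{Step 2:} \emph{The remainder.} Let $\gamma=\alpha^{m+1}$, so that $\alpha(Q,R)^{m+1}\le(N+2)^m\gamma(Q,R)$. By Taylor's formula, \eqref{eq:diag} with $\theta=\eta/16$, and \eqref{eq:chain},
\begin{align*}
|e_Q|&\le\sup_{0\le\tau\le1}\big|D^{m+1}F_Q(A_{\tau,p_Q})[(A-A^{p_Q})^{m+1}]\big|\\
&\lesssim\sup_{0\le\tau\le1}\sum_{R\in\dd}2^{\eta N/8}\,\kappa\,w_{A_{\tau,p_Q}}\,\gamma(Q,R).
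\end{align*}
The matrices $A_{\tau,p}$ form a compact subset of $L^\infty$. By \eqref{eq:ww}, there are finitely many of them, say $A'_1,\dots,A'_\nu$, such that $w_{A_{\tau,p}}\lesssim2^{\eta N/8}\sum_{l=1}^\nu w_{A'_l}$ for all $\tau$ and $p$. Step 1 and Lemma \ref{lem:avg} now show that $e\in\Car$.

\smallskip
Finally, let $d_Q=F_Q(A)-F_Q(A_0)=T_Q+e_Q$. Then $d\in\Car$ if and only if $T\in\Car$. Also $\sum_{Q\ni y}e_Q^2$ is $\omega_0$-integrable, hence finite a.e. The last assertion follows from parts (a) and (c) of Lemma \ref{lem:dyadic}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:all}}

Take $K$ to be a single point, with $A^p=A_0$, so that $\alpha_R=|H|_R$. A Whitney cube $I$ is contained in $B(X,\delta(X)/2)$ for each $X\in I$. Hence $\|H\|_{L^\infty(I)}\le\inf_I\varrho(H)$, and \eqref{eq:disc} gives $\alpha^{m+1}\in\Car$. Parts (a) and (b) follow from Proposition \ref{prop:taylor}.

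For (c), write $T^m(\tau H)=\sum_{s=1}^m\tau^st^{(s)}$, where the sequences $t^{(s)}$ do not depend on $\tau$. If this lies in $\Car$ for $m$ distinct non-zero values of $\tau$, then every $t^{(s)}$ lies in $\Car$, by inverting a Vandermonde matrix. Now apply (a) again. \qed

\subsection{Proof of Theorem \ref{thm:four}}

In view of Theorem \ref{thm:all}(a) with $m=1$, it suffices to prove the following.

\begin{lemma}\label{lem:bmo}
For every bounded $H$, one has $T^1(H)\in\Car$ if and only if $\Var(H)\in\BMO(\omega_0)$.
\end{lemma}

\begin{proof}
All solutions and averages in this proof refer to $L_0$ and $\omega_0$. By \eqref{eq:DF},
\[
T_Q:=T^1_Q(H)=-\iint_\Omega H\nabla v_Q\cdot\nabla G_0\,dX.
\]
Lemma \ref{lem:kernel} gives $\iint_\Omega|\nabla v_Q|\,|\nabla G_0|\,dX\lesssim1$. Since $\sum_{\widehat Q=P}\omega_0(Q)v_Q=0$, the functions $\sum_{Q\in\dd_k}T_Q\one_Q$ are bounded martingale differences.

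Write $f_Q$ for the average of $f$ on $Q$, and $c_Q(f)=f_Q-f_{\widehat Q}$. If $f$ is Lipschitz, then $|c_Q(f)|\lesssim_f\ell(Q)$, and the martingale expansion of $f$ gives $u_f=f_{\pom}+\sum_Qc_Q(f)\,\omega_0(Q)\,v_Q$. The series of gradients converges absolutely in $L^1(|\nabla G_0|\,dX)$. Therefore
\begin{equation}\label{eq:VT}
\Var(H)(f)=\sum_Qc_Q(f)\,T_Q\,\omega_0(Q).
\end{equation}

Suppose that $T\in\Car$. Then $b=\sum_QT_Q\one_Q$ converges in $L^2(\omega_0)$ to a function in dyadic BMO, and $\Var(H)(f)=\int fb\,d\omega_0$ by \eqref{eq:VT}. Telescoping shows that
\[
b_Q=-\frac1{\omega_0(Q)}\iint_\Omega H\nabla u_Q\cdot\nabla G_0\,dX.
\]
So $|b_Q-b_{Q'}|\lesssim\|H\|$ for neighbors of the same generation, by Lemma \ref{lem:kernel}. Every surface ball is covered by boundedly many pairwise neighboring cubes of one generation and of comparable size. Thus $b\in\BMO(\pom,\omega_0)$.

Conversely, suppose that $b\in\BMO(\pom,\omega_0)$ represents $\Var(H)$. Taking $f=1$ shows that $b$ has mean zero. Since $c(b)\in\Car$, it is enough to show that the bounded sequence $t=T-c(b)$ vanishes. By \eqref{eq:VT},
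\begin{equation}\label{eq:t}
\sum_Rc_R(f)\,t_R\,\omega_0(R)=0\qquad\text{for all Lipschitz }f.
\end{equation}
Fix $Q$, and for large $k$ let $f_k=(1-2^k\dist(\cdot,Q))_+$. By Lemma \ref{lem:pde}(a), the set $U_k=\{y\notin Q:\dist(y,Q)\le C2^{-k}\}$ has $\omega_0(U_k)\lesssim_Q2^{-\beta k}$. The sum
\[
\sum_{R\in\dd_l}|c_R(f_k-\one_Q)|\,\omega_0(R)
\]
is at most $2\omega_0(U_k)$ for $l\le k$, and at most $C2^{k-l}\omega_0(U_k)$ for $l>k$. Letting $k\to\infty$, we conclude that \eqref{eq:t} holds for $f=\one_Q$. This says that $\sum_{R\supset Q}t_R=0$. As $Q$ is arbitrary, $t=0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:osc}}

In (i), let $K\subset(0,\infty)$ be a compact interval containing the values of $a$, and put $A^p=pA_0$ and $A=aA_0$. Then $\omega_{A^p}=\omega_0$. In (ii), let $K$ be the set of constant matrices in $\El_{\Lambda/2}$ and put $A^p=p$. After a linear change of variables, the theorem of David and Jerison \cite{DJ} and Semmes \cite{S} shows that each $\omega_p$ is $A_\infty$ with respect to surface measure, and hence with respect to $\omega_0$.

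Let $\phi$ denote $a$ in case (i) and $A$ in case (ii). Let $p_R$ be the average of $\phi$ over a Whitney cube containing a corkscrew point of $R$. If $X$ lies in a Whitney cube $I$, then $B(X,\delta(X)/2)$ contains $I$ and meets every Whitney cube touching $I$ in positive measure. The Harnack chain condition therefore gives
\[
\alpha_R\lesssim\sum_I\inf_I\osc\phi,
\]
where the sum runs over the boundedly many Whitney cubes with $\ell(I)\approx\ell(R)$ and $\dist(I,R)\lesssim\ell(R)$. By \eqref{eq:disc} and \eqref{eq:ops} we get $\alpha^{m+1}\in\Car$, with $m=1$ in case (i). So Proposition \ref{prop:taylor} applies, and (ii) is proved.

To finish (i), note that $F_Q(\lambda A')=F_Q(A')$ for constants $\lambda>0$. Hence $DF_Q(pA_0)[H]=DF_Q(A_0)[H/p]$ and $DF_Q(A_0)[A_0]=0$. It follows that
\[
T_Q-T_Q^1\big((\log a)A_0\big)=DF_Q(A_0)\Big[\Big(\frac a{p_Q}-1-\log\frac a{p_Q}\Big)A_0\Big].
\]
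By \eqref{eq:kernel} and \eqref{eq:chain}, the right side is bounded by $C\sum_R\kappa\,w_{A_0}\,\alpha(Q,R)^2$. This is a sequence in $\Car$, by Lemma \ref{lem:avg} with $A'=A_0$ and $\gamma=\alpha^2$. Lemma \ref{lem:bmo} completes the proof. \qed

\subsection{Proof of Theorem \ref{thm:sharp}}

Take $D_0=B(0,1/8)$, so that $\omega_0$ is normalized surface measure on $\mathbb S^n$. Let $\langle\cdot,\cdot\rangle$ be the inner product of $L^2(\omega_0)$, and let $P_rf(\xi)=u_f(r\xi)$. Outside $D_0$ we have $\nabla G_0=-X/(|\mathbb S^n|\,|X|^{n+1})$. So, for a bounded scalar function $\psi$ vanishing on $D_0$,
\begin{equation}\label{eq:ball}
\Var(\psi\,\Id)(f)=\int_0^1\big\langle\psi(r\,\cdot),\partial_rP_rf\big\rangle\,dr.
\end{equation}
In particular $\Var(\psi\,\Id)=0$ if $\psi$ is radial. For $k\ge2$ set
\[
r_k=1-2^{-k},\qquad\Sigma_k=\{r_k\le|X|<r_{k+1}\},\qquad f_k(\xi)=(\xi_1^2+\xi_2^2)\cos(2^k\vartheta),
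\]
where $\vartheta$ is the polar angle of $(\xi_1,\xi_2)$. We extend $f_k$ so that it is constant along rays.

\smallskip
\noindent\textbf{Step 1:} \emph{If $c_k\approx k^{-1/2}$ and $\psi=\sum_kc_kf_k\one_{\Sigma_k}$, then $\Var(\psi\,\Id)\notin\BMO(\omega_0)$.} The function $f_k$ involves only spherical harmonics of degree $l\ge2^k$. It has $L^2$ norm $\approx1$ and Lipschitz constant $\lesssim2^k$. So a fixed part of its norm comes from the degrees $2^k\le l\le C2^k$, for which $r_{k+1}^l-r_k^l\gtrsim1$. Hence $\langle f_k,(P_{r_{k+1}}-P_{r_k})f_k\rangle\gtrsim1$.

The operators $P_r$ preserve the frequency in $\vartheta$. For $f=\sum_{k\le k_1}c_kf_k$, formula \eqref{eq:ball} thus gives
\[
\Var(\psi\,\Id)(f)\gtrsim\sum_{k\le k_1}c_k^2\approx(\log k_1)^{1/2}\|f\|_{L^2(\omega_0)}.
\]
So $\Var(\psi\,\Id)$ is not even represented by an $L^2$ function.

\smallskip
\noindent\textbf{Step 2:} \emph{The perturbation.} For $t\in[-1,1]$, let $\zeta_t$ be a $1$-periodic step function on $\mathbb R$ which takes the value $l\in\{0,\dots,m+1\}$ on a fraction $2^{-m-1}\binom{m+1}l(1+(-1)^lt)$ of each period. For $x\ge0$, the mean of $(1+x\zeta_t)^{-1}$ is $h_0(x)+t\,h_1(x)$, where
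\[
h_0(x)=2^{-m-1}\sum_{l=0}^{m+1}\binom{m+1}l\frac1{1+lx},\qquad
h_1(x)=\frac{2^{-m-1}(m+1)!\,x^{m+1}}{\prod_{l=1}^{m+1}(1+lx)}.
\]
Choose $g_k:\Sigma_k\to[-1,1]$, constant on the cells of a fine cubical grid, with $|g_k-f_k|\le1/k$. Let $\rho_k=k^{-1/(2m+2)}$. For frequencies $\lambda_k$ to be chosen, and for $\tau\in[0,1]$, define on $\Sigma_k$
\begin{align*}
H(X)&=\rho_k\operatorname{diag}\big(\zeta_{g_k(X)}(\lambda_kX_1),\dots,\zeta_{g_k(X)}(\lambda_kX_{n+1})\big),\\
a_\tau(X)&=\big(h_0(\tau\rho_k)+g_k(X)\,h_1(\tau\rho_k)\big)^{-1}.
\end{align*}
For $|X|<r_2$ put $H=0$ and $a_\tau=1$. Since $\sum_k\rho_k^q<\infty$ for $q>2m+2$, we have $\varrho(H)\in\CM_q$ for all such $q$.

\smallskip
\noindent\textbf{Step 3:} \emph{The frequencies.} Let $A_\tau^k$ be equal to $\Id+\tau H$ for $|X|<r_{k+1}$, and to $a_\tau\Id$ elsewhere. Thus $A_\tau^1=a_\tau\Id$. Suppose that $\lambda_2,\dots,\lambda_{k-1}$ have been chosen.

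On each cell of $\Sigma_k$, the matrix $\Id+\tau H$ is periodic and diagonal, and its $l$-th entry depends only on $X_l$. The cell problems are then one-dimensional, and the homogenized matrix is given by the harmonic means, that is, by $a_\tau\Id$. By periodic homogenization and the locality of $G$-convergence \cite[Chapters 1 and 5]{JKO}, we have $G_{A^k_\tau}\to G_{A_\tau^{k-1}}$ in $L^2(\Omega)$ as $\lambda_k\to\infty$. The convergence is uniform in $\tau$, because these functions are uniformly Lipschitz in $\tau$ with values in $W_0^{1,2}(\Omega)$. By the interior estimates of De Giorgi and Nash, it is also uniform on the sphere $|X|=r_{k+2}$.

Outside that sphere the two operators coincide. By the maximum principle and Remark \ref{rem:comp}, we may therefore fix $\lambda_k$ so that $\omega_{A_\tau^k}$ and $\omega_{A_\tau^{k-1}}$ are within a factor $1+2^{-k}$ of each other for all $\tau\in[0,1]$. Using also \eqref{eq:lip}, we get
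\[
|F_Q(A^k_\tau)-F_Q(A_\tau^{k-1})|\lesssim\min\big\{2^{-k},(2^k\ell(Q))^{\eta/2}\big\}.
\]
Summing in $k$ and using Remark \ref{rem:cont},
\begin{equation}\label{eq:hom}
|F_Q(\Id+\tau H)-F_Q(a_\tau\Id)|\lesssim\ell(Q)^{\eta/4},\qquad Q\in\dd,\ \tau\in[0,1].
\end{equation}

\smallskip
\noindent\textbf{Step 4:} \emph{$T^m(H)\in\Car$.} The map $\tau\mapsto a_\tau\in L^\infty$ is smooth. By Proposition \ref{prop:smooth} and \eqref{eq:LK}, the first $m$ derivatives in $\tau$ of the difference in \eqref{eq:hom} are $O(\ell(Q)^{\eta/8})$. Next, $a_\tau$ differs from a radial function by $O(\tau^{m+1})$ in $L^\infty$, and a radial scalar coefficient has elliptic measure $\omega_0$. Hence $F_Q(a_\tau\Id)=F_Q(\Id)+O(\tau^{m+1})$ by \eqref{eq:lip}. It follows that $|T_Q^m(H)|\lesssim\ell(Q)^{\eta/8}$, which implies \eqref{eq:crit}. If $m=1$, Lemma \ref{lem:bmo} gives $\Var(H)\in\BMO(\omega_0)$.

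\smallskip
\noindent\textbf{Step 5:} \emph{$\omega_{\Id+H}\notin A_\infty(\omega_0)$.} By \eqref{eq:hom} and Lemma \ref{lem:dyadic}(a), it suffices to prove this for $a_1\Id$. On $\Sigma_k$,
\[
\log a_1=-\log h_0(\rho_k)-c_kf_k+O(1/k),\qquad c_k=\frac{h_1(\rho_k)}{h_0(\rho_k)}\approx k^{-1/2}.
\]
Since $|\rho_{k+1}-\rho_k|\lesssim1/k$, we have $\osc a_1\lesssim k^{-1/2}$ on $\Sigma_k$. So $\osc a_1\in\CM_4$, and Theorem \ref{thm:osc}(i) applies.

The radial term does not contribute to $\Var((\log a_1)\Id)$. The term $O(1/k)$ contributes an element of $\BMO(\omega_0)$, by \eqref{eq:kernel} and Lemmas \ref{lem:avg} and \ref{lem:bmo}, because $\sum_kk^{-2}<\infty$. By Step 1 the contribution of the remaining term is not in $\BMO(\omega_0)$. Hence $\omega_{a_1\Id}\notin A_\infty(\omega_0)$, and the proof of Theorem \ref{thm:sharp} is finished. \qed

\begin{thebibliography}{99}

\bibitem{AHMT2}
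M.~Akman, S.~Hofmann, J.~M. Martell, and T.~Toro.
Perturbation of elliptic operators in 1-sided NTA domains satisfying the capacity density condition.
{\em Forum Math.}, 35:245--295, 2023.

\bibitem{AHMT1}
M.~Akman, S.~Hofmann, J.~M. Martell, and T.~Toro.
Square function and non-tangential maximal function estimates for elliptic operators in 1-sided NTA domains satisfying the capacity density condition.
{\em Adv. Calc. Var.}, 16:731--766, 2023.

\bibitem{AZ}
K.~Astala and M.~Zinsmeister.
Teichm\"uller spaces and BMOA.
{\em Math. Ann.}, 289:613--625, 1991.

\bibitem{B}
S.~M. Buckley.
Summation conditions on weights.
{\em Michigan Math. J.}, 40:153--170, 1993.

\bibitem{CFK}
L.~A. Caffarelli, E.~B. Fabes, and C.~E. Kenig.
Completely singular elliptic-harmonic measures.
{\em Indiana Univ. Math. J.}, 30:917--924, 1981.

\bibitem{CDMT}
M.~Cao, \'O.~Dom\'inguez, J.~M. Martell, and P.~Tradacete.
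On the $A_\infty$ condition for elliptic operators in 1-sided NTA domains satisfying the capacity density condition.
arXiv:2101.06064.

\bibitem{CHM}
J.~Cavero, S.~Hofmann, and J.~M. Martell.
Perturbations of elliptic operators in 1-sided chord-arc domains. Part I.
{\em Trans. Amer. Math. Soc.}, 371:2797--2835, 2019.

\bibitem{CHMT}
J.~Cavero, S.~Hofmann, J.~M. Martell, and T.~Toro.
Perturbations of elliptic operators in 1-sided chord-arc domains. Part II.
{\em Trans. Amer. Math. Soc.}, 373:7901--7935, 2020.

\bibitem{CF}
R.~R. Coifman and C.~Fefferman.
Weighted norm inequalities for maximal functions and singular integrals.
{\em Studia Math.}, 51:241--250, 1974.

\bibitem{D}
B.~E.~J. Dahlberg.
On the absolute continuity of elliptic measures.
{\em Amer. J. Math.}, 108:1119--1138, 1986.

\bibitem{DGMQ}
G.~David, A.~Gloria, S.~Mayboroda, and S.~Qi.
Periodic homogenization and harmonic measures.
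arXiv:2504.17396.

\bibitem{DJ}
G.~David and D.~Jerison.
Lipschitz approximation to hypersurfaces, harmonic measure, and singular integrals.
{\em Indiana Univ. Math. J.}, 39:831--845, 1990.

\bibitem{FJK}
E.~B. Fabes, D.~S. Jerison, and C.~E. Kenig.
Necessary and sufficient conditions for absolute continuity of elliptic-harmonic measure.
{\em Ann. of Math. (2)}, 119:121--141, 1984.

\bibitem{F}
R.~Fefferman.
A criterion for the absolute continuity of the harmonic measure associated with an elliptic operator.
{\em J. Amer. Math. Soc.}, 2:127--135, 1989.

\bibitem{FKP}
R.~A. Fefferman, C.~E. Kenig, and J.~Pipher.
The theory of weights and the Dirichlet problem for elliptic equations.
{\em Ann. of Math. (2)}, 134:65--124, 1991.

\bibitem{FP}
J.~Feneuil and B.~Poggi.
Generalized Carleson perturbations of elliptic operators and applications.
arXiv:2011.06574.

\bibitem{GR}
J.~Garc\'ia-Cuerva and J.~L. Rubio de Francia.
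{\em Weighted norm inequalities and related topics}.
North-Holland, Amsterdam, 1985.

\bibitem{JK}
D.~S. Jerison and C.~E. Kenig.
Boundary behavior of harmonic functions in nontangentially accessible domains.
{\em Adv. in Math.}, 46:80--147, 1982.

\bibitem{JKO}
V.~V. Jikov, S.~M. Kozlov, and O.~A. Oleinik.
{\em Homogenization of differential operators and integral functionals}.
Springer, Berlin, 1994.

\bibitem{KP}
C.~E. Kenig and J.~Pipher.
The Dirichlet problem for elliptic equations with drift terms.
{\em Publ. Mat.}, 45:199--217, 2001.

\bibitem{K}
R.~Killip.
Perturbations of one-dimensional Schr\"odinger operators preserving the absolutely continuous spectrum.
{\em Int. Math. Res. Not.}, 2002(38):2029--2061, 2002.

\bibitem{LS}
J.~Lierl and L.~Saloff-Coste.
Scale-invariant boundary Harnack principle in inner uniform domains.
{\em Osaka J. Math.}, 51:619--656, 2014.

\bibitem{MPT}
E.~Milakis, J.~Pipher, and T.~Toro.
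Harmonic analysis on chord arc domains.
{\em J. Geom. Anal.}, 23:2091--2157, 2013.

\bibitem{MM}
L.~Modica and S.~Mortola.
Construction of a singular elliptic-harmonic measure.
{\em Manuscripta Math.}, 33:81--98, 1980/81.

\bibitem{S}
S.~Semmes.
Analysis vs.\ geometry on a class of rectifiable hypersurfaces in $\mathbb R^n$.
{\em Indiana Univ. Math. J.}, 39:1005--1035, 1990.

\end{thebibliography}

\end{document}
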